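\documentclass{article}
\usepackage[a4paper, margin=1.2in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\newcommand{\ep}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\W}{\mathcal W}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Approximation Schemes for Vehicle Routing in Planar Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In {\sc Capacitated Vehicle Routing}, tours based at a depot must serve a set of clients, at most $Q$ per tour, at minimum total length. Approximation schemes are known for undirected planar graphs. We study planar \emph{digraphs}, which model road networks with one-way streets. For arbitrary $Q$, we give a quasi-polynomial-time approximation scheme that exceeds the capacity by a factor of at most $1+\ep$. The excess is unavoidable: without it the problem is APX-hard, in contrast to the undirected case. For bounded $Q$, we give an efficient polynomial-time approximation scheme with no excess. Our main tool is a structure theorem: tours in a planar digraph can be routed through polylogarithmically many portals per region, provided they may traverse the arcs of one cheap circulation backward.
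\end{abstract}

\section{Introduction}

An instance of {\sc Capacitated Vehicle Routing} consists of a directed graph with nonnegative arc lengths, a \emph{depot} $r$, a set $S$ of \emph{clients}, and a \emph{capacity} $Q$. A solution is a set of directed closed walks through $r$, called \emph{tours}. Each client is served by one tour that passes through it, and each tour serves at most $Q$ clients. The \emph{cost} of a solution is its total length.

Becker, Klein, and Schild~\cite{BKS} gave a polynomial-time approximation scheme (PTAS) for undirected planar graphs and bounded $Q$. They were motivated by road networks, and they asked about efficient schemes and about unbounded capacity. Road networks have one-way streets, however, and the undirected methods depend on symmetry. Those methods move the point where a tour crosses a separator to a nearby \emph{portal}, and pay for the trip there and back. On a one-way street, the way back can be as long as an entire tour.

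In this paper we take up both questions for planar digraphs with arbitrary lengths. Bounded capacity turns out to behave as it does in undirected graphs. Unbounded capacity does not, and we show that an arbitrarily small relaxation of the capacity removes the obstacle.

\subsection{Related Work}

\subsubsection*{Capacitated Vehicle Routing}
For general symmetric metrics there are constant-factor algorithms~\cite{HR,BTV}. With arbitrary capacity, there is a PTAS for trees~\cite{MZ} and a quasi-polynomial-time approximation scheme (QPTAS) for bounded treewidth~\cite{JS}. In the Euclidean plane, the QPTAS of Das and Mathieu~\cite{DM} was recently improved to a PTAS~\cite{FGMRS}. For undirected planar graphs, Cohen-Addad, Filtser, Klein, and Le~\cite{CFKL} made the scheme of~\cite{BKS} efficient, and Cohen-Addad, Le, Pilipczuk, and Pilipczuk~\cite{CLPP} gave a QPTAS for arbitrary capacity.

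For asymmetric lengths, the published guarantees that we know of are constant factors at best. This includes the asymmetric traveling salesman problem, in planar digraphs~\cite{OS} and in general~\cite{STV,Vygen}, and its variants with several vehicles~\cite{CT}. We know of no earlier approximation scheme for capacitated routing in planar digraphs, even with bounded capacity.

\subsubsection*{Decompositions and embeddings}
Portals and dynamic programming over them go back to Arora~\cite{Arora}. The planar schemes above embed the graph into one of low treewidth~\cite{BKS,CFKL,CLPP}. Le~\cite{Le} recently achieved treewidth $O(\log n/\ep)$ with expected distortion $1+\ep$. He hits every ball that holds much of the solution by a small set of centers, separates the graph by shortest paths from these centers, and thickens the paths. Our separator follows this outline. For planar digraphs, Thorup~\cite{Thorup} introduced separators made of directed paths, which were later used for directed $\ell_1$ embeddings~\cite{KS}.

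We borrow three further ideas. Shifting along a sorted list is the linear grouping of Fernandez de la Vega and Lueker~\cite{FL}. The analysis in Lemma~\ref{lem:balance} adapts the exponential potential used for length-constrained expander decompositions~\cite{HRG,HLSW}. Lemma~\ref{lem:loads} uses Karger's method of bounding all cuts of a random sample at once~\cite{Karger}.

\subsection{Main Contributions}

Our main result covers every capacity.

\begin{theorem}\label{thm:main}
There is an algorithm that, given $\ep>0$ and an instance of {\sc Capacitated Vehicle Routing} on an $n$-vertex planar digraph, runs in time $2^{(\log n/\ep)^{O(1)}}$ and returns tours that each serve at most $(1+\ep)Q$ clients and whose cost is at most $1+\ep$ times the optimum for capacity $Q$.
\end{theorem}

The capacity is respected exactly if $\ep<1/Q$ or $Q\ge|S|$. So Theorem~\ref{thm:main} is an ordinary QPTAS for polylogarithmic $Q$, and also for a single asymmetric tour through a given set of clients. In general, the excess cannot be avoided unless NP has quasi-polynomial-time algorithms.

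\begin{theorem}\label{thm:hard}
For some $\ep_0>0$, it is NP-hard to approximate {\sc Capacitated Vehicle Routing} in planar digraphs within a factor $1+\ep_0$, even if all lengths are $0$ or $1$.
\end{theorem}

For bounded capacity we obtain an efficient PTAS, by a short argument that uses no embedding.

\begin{theorem}\label{thm:eptas}
There is an algorithm that, given $\ep>0$ and an instance on a planar digraph, runs in time $f(Q,\ep)\,n^{O(1)}$ and returns a feasible solution of cost at most $1+\ep$ times optimal.
\end{theorem}

How can portals be used when a vehicle cannot come back? Suppose the crossing points lie in order along a one-way street. An arriving vehicle can drive on to the next portal, and a departing vehicle can start from the previous one. The catch is that a few spare vehicles must be brought from the end of the street to its beginning. Our structure theorem (Theorem~\ref{thm:structure}) shows that the separators can be chosen so that a single cheap circulation supplies all the spare vehicles. To find them, we reweight the graph by vertex potentials until nearby places with heavy traffic are also well connected. We then cut along \emph{ellipses}. These are unchanged by potentials, so the algorithm can enumerate them without knowing the reweighting.

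What happens to the capacity? Vehicles now swap routes at portals, possibly polynomially many times, and their loads can drift far from $Q$. We show that a few random exchanges per tour correct the drift, and that the exchanges can be routed cheaply because they nearly cancel across every cut.

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:structure} proves the structure theorem, and Section~\ref{sec:qptas} derives Theorem~\ref{thm:main} from it. Sections~\ref{sec:eptas} and~\ref{sec:hard} prove Theorems~\ref{thm:eptas} and~\ref{thm:hard}, and can be read independently. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}

Let $G=(V,E)$ be a planar digraph with $n$ vertices, lengths $c$, and distances $d$. The words \emph{connected}, \emph{component}, and \emph{adjacent} refer to the underlying undirected graph. A \emph{circulation} is a multiset of arcs in which each vertex has equal in-degree and out-degree. We write $x^+=\max\{x,0\}$.

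A \emph{potential} is a function $\pi$ with $\pi(v)\le\pi(u)+c(u,v)$ for every arc $(u,v)$. Its \emph{reduced lengths} are $c_\pi(u,v)=c(u,v)+\pi(u)-\pi(v)\ge0$. On every arc,
\begin{equation}\label{eq:var}
|\pi(u)-\pi(v)|\le c(u,v)+c_\pi(u,v).
\end{equation}

A \emph{root path} of a rooted forest joins a vertex to the root of its tree.

\begin{lemma}[\cite{Le,Thorup}]\label{lem:sep}
Given a vertex-weighted planar graph and a spanning forest of $t$ rooted trees, there are $O(\sqrt t)$ root paths whose removal leaves components of at most half the total weight. For $t=1$, three paths suffice, and they can be found in linear time.
\end{lemma}

We also use the cut-counting theorem: for an integer $\alpha\ge1$, a $t$-edge-connected multigraph on $k$ vertices has at most $k^{2\alpha}$ cuts of size at most $\alpha t$~\cite{Karger}.

\subsection{Problem Statement}

Clients have unit demand, and $r\notin S$. A tour may pass through a client without serving it. We write $OPT$ for the optimal cost and $\rho(v)=d(r,v)+d(v,r)$, which we assume is finite for all clients. A tour that serves $v$ has length at least $\rho(v)$, so
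\begin{equation}\label{eq:lb}
\sum_{v\in S}\rho(v)\le Q\cdot OPT .
\end{equation}
We assume that $1/\ep$ is an integer and at least $2$. It suffices to prove our guarantees with $O(\ep)$ in place of $\ep$. Stated running times omit a factor polynomial in the bit size of the input.

In Sections~\ref{sec:structure} and~\ref{sec:qptas} we assume that $G$ is strongly connected, that lengths are integers in $[1,n^{O(1)}]$, and that $1/\ep\le n$. The last assumption is harmless, since otherwise an exact $2^{O(n)}$-time algorithm is fast enough. For the others, let $D=\max_{v\in S}\rho(v)\le OPT$; the case $D=0$ is trivial. Some optimal solution consists of at most $2|S|$ shortest paths, each of length at most $2D$. Delete the arcs longer than $2D$, keep the strong component of $r$, and replace $c$ by $1+\lfloor 2n^2c/(\ep D)\rfloor$. In the original units, this costs at most $\ep D$.

\section{Portal Networks}\label{sec:structure}

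A \emph{hierarchy} is a rooted tree of \emph{regions} with all leaves at depth $h=\lceil\log_2n\rceil$. Each region $R$ has a client set $S_R$. The root has $S$, the children of $R$ partition $S_R$, and a leaf has at most one client. Each region \emph{owns} some \emph{portals}. A portal is located at a vertex of $G$, and several may share a vertex. A leaf owns only its client. The \emph{bag} $P_R$ consists of the depot and the portals owned by $R$ and its ancestors.

The \emph{network} of the hierarchy has the depot and the portals as its nodes. It has an arc $(a,b)$ of length $d(a,b)$ whenever $a$ and $b$ share a bag. Given a circulation $Y$ in the network, a \emph{relaxed tour} is a closed walk through the depot that follows network arcs forward and may also traverse arcs of $Y$ backward. Its cost is the length of its forward arcs. Each of its clients is served by a designated forward arc entering that client.

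\begin{theorem}\label{thm:structure}
Let $n^{-O(1)}\le\delta<1$, and fix tours in $G$ of total length $L\le n^{O(1)}$ that serve $S$. There are a hierarchy, a circulation $Y$ in its network, and for each tour a relaxed tour serving the same clients, such that:
\begin{enumerate}[nosep]
\item $Y$ has length at most $\delta L$, and the relaxed tours cost at most $(1+\delta)L$ in total;
\item each arc of the multiset $Y$ is traversed backward at most once in total;
\item each region has $(\log n/\delta)^{O(1)}$ children and portals, and an \emph{advice string} of that many bits. A fixed polynomial-time procedure computes the client sets of the children of $R$ from the advice strings of $R$ and its ancestors.
\end{enumerate}
\end{theorem}

\subsection{Balancing the lengths}

Let $\W$ be a multiset of walks of total length $C\le n^{O(1)}$. For a potential $\pi$, put
\[B(\pi)=C+c_\pi(\W).\]
By~\eqref{eq:var}, the total variation of $\pi$ along $\W$ is at most $B(\pi)$.

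We consider lengths of the form $\ell=c+\sum_iw_ic_{\pi_i}$, where the $\pi_i$ are potentials, $w_i\ge0$, and $\sum_iw_i\le1$. They satisfy $c\le\ell\le U$ for a fixed $U=n^{O(1)}$. A \emph{scale} is a power of two in $[2^{-5},2nU]$. Let $\mu(v)$ be the total $\ell$-length of the traversals by $\W$ of arcs incident to $v$.

\begin{lemma}\label{lem:balance}
For some $\Lambda=O(\log^2n)$ there are such lengths $\ell$ with $\ell(\W)\le2C$ and the following property. Let $T$ be a scale, and let $X,X'$ be sets of vertices within undirected $\ell$-distance $8T$ of a vertex $p$. If a potential $\pi$ has $\pi(x)-\pi(x')\ge g>0$ for all $x\in X$ and $x'\in X'$, then
\[g\cdot\min\{\mu(X),\mu(X')\}\le\Lambda\,T\,B(\pi).\]
\end{lemma}

\begin{proof}
Start with $\ell=c$, which suffices if $C=0$. While the property fails for some $T,p,X,X',\pi,g$, add $w\,c_\pi$ to $\ell$, where $w=T/g$. Call $\sigma=wB(\pi)$ the \emph{price} of this step. We show that the total price never exceeds $C$. This gives $\sum_iw_i\le1$ and $\ell(\W)\le2C$. It also gives termination, since $g$ is at most the diameter of $G$.

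Let $\omega(u,v)=\sum_iw_i|\pi_i(u)-\pi_i(v)|$. By~\eqref{eq:var}, this pseudometric is at most the undirected $\ell$-distance. Define
\[F_T(v)=\sum_{u\in V}e^{-\omega(u,v)/T}\in[1,n],\qquad \Phi=\sum_T\sum_v\mu(v)\ln F_T(v).\]
Let $J$ be $\ln n$ times the number of scales. Initially $\Phi\le2CJ$, and always $\Phi\ge0$.

Consider a step. Choose $\gamma$ with $\pi\ge\gamma+g/2$ on $X$ and $\pi\le\gamma-g/2$ on $X'$. By symmetry, assume that the vertices with $\pi\le\gamma$ contribute at least half of $F_T(p)$. For $x\in X$ we have $\omega(p,x)\le8T$, so these vertices contribute at least an $e^{-16}/2$ fraction of $F_T(x)$. The step multiplies each of their terms by at most $e^{-1/2}$. Hence $\ln F_T(x)$ drops by at least an absolute constant $\alpha>0$, and no value of $F$ increases.

Since the property failed, $\mu(X)>\Lambda\sigma$. The step raises $\mu(V)$ by at most $2\sigma$. So $\Phi$ changes by at most $-\alpha\Lambda\sigma+2J\sigma$, which is $-2J\sigma$ for $\Lambda=4J/\alpha$. The total price is therefore at most $C$.
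\end{proof}

\subsection{Ellipses}

Let $A\subseteq V$, and let $d_A$ denote distance in $G[A]$. An \emph{ellipse} in $A$, with \emph{foci} $p,q$ and \emph{width} $\kappa$, is a nonempty set
\[H=\{v\in A: d_A(p,v)+d_A(v,q)\le\kappa\}.\]
With each of its vertices $v$, it contains the shortest $p$-to-$v$ and $v$-to-$q$ paths of $G[A]$. In particular it is connected. The next lemma says that its boundary behaves like two one-way streets.

\begin{lemma}\label{lem:chain}
Let $H$ be an ellipse of width $\kappa$, and let $U$ be a component of $G-H$. The vertices of $H$ adjacent to $U$ can be arranged in two sequences so that $d(z,z')\le2\kappa$ whenever $z$ precedes $z'$ in the same sequence.
\end{lemma}

\begin{proof}
Let the vertices be $z_1,\dots,z_m$, and assume $m\ge3$. Contract $U$ to a vertex $u$, and keep one edge $uz_i$ for each $i$. Let $P_i$ be the $p$-to-$z_i$ path in a shortest-path tree of $G[A]$, and let $Q_i$ be a shortest $z_i$-to-$q$ path. These paths lie in $H$ and have length at most $\kappa$.

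Consider the plane graph formed by the paths $P_i$ and the edges $uz_i$. Deleting $u$ leaves a tree, so every face is incident to $u$. Choose a face whose closure contains $q$. Number the $z_i$ in cyclic order around $u$ so that this face lies between $uz_m$ and $uz_1$.

For $i<j<k$, the tree path from $z_i$ to $z_k$ and the edges $uz_i,uz_k$ form a cycle. The edge $uz_j$ is on one side of it and the chosen face is on the other. Since $Q_j$ avoids $u$, it meets $P_i\cup P_k$. Consequently, $Q_j$ meets every $P_k$ with $k>j$, or it meets every $P_i$ with $i<j$. List the vertices of the first kind in increasing order and the others in decreasing order. If $Q_j$ meets $P_k$, then $d(z_j,z_k)\le2\kappa$.
\end{proof}

Fix a client set $S_R$. A connected set $H$ is \emph{light} if some component of $G-H$ contains at least half of $S_R$, and \emph{heavy} otherwise. \emph{Any two heavy sets intersect.} Indeed, if $H$ is heavy and $H'$ avoids it, then $H'$ lies in a component $U$ of $G-H$. The set $V\setminus U$ is connected, avoids $H'$, and contains more than half of $S_R$, so $H'$ is light.

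\subsection{A separator made of ellipses}

A \emph{frame} consists of a list of connected vertex sets, called \emph{holes}, and a \emph{base} vertex. A vertex outside the holes is on the \emph{border} if it is the base or is adjacent to a hole. The \emph{arena} $A$ is the set of vertices on border-to-border walks that avoid the holes.

Fix a frame, a set $S_R$ of at least two clients, and a multiset $\W$ of border-to-border walks in $G[A]$ that pass through every client of $S_R$. We call these walks \emph{cores}. Define $C$ and $B$ from $\W$ as above, and fix an integer $N\ge8\ln n$.

Let $\chi(H)$ count the traversals by cores of arcs with exactly one end in $H$. An ellipse $H$ in $A$, with foci $p,q$ and width $\kappa$, is \emph{cheap} if
\begin{enumerate}[label=(\alph*),nosep]
\item $\kappa\,\chi(H)=O(C\log n/N)$;
\item $\chi(H)\,(\pi(p)-\pi(q))\le O(\Lambda)\,B(\pi)$ for every potential $\pi$; and
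\item $H$ is a single vertex, or it contains no border vertex and at most half of $S_R$.
\end{enumerate}
Condition (a) will pay for detours to portals. Condition (b) will pay for bringing spare vehicles back from $q$ to $p$.

\begin{lemma}\label{lem:ellipses}
If the frame has at most $N$ holes, there are $O(\sqrt N\log^2n)$ cheap ellipses, each of them light or with equal foci, whose removal from $G[A]$ leaves components with at most half of $S_R$ each.
\end{lemma}

\begin{proof}
Take $\ell$ and $\mu$ from Lemma~\ref{lem:balance}, and let $\dist$ be $\ell$-distance in $G[A]$. The length $\ell$ is a positive multiple of $c$ plus a difference of vertex values, and $\ell\ge c$. Hence every nonempty set $\{v:\dist(p,v)+\dist(v,q)\le\kappa\}$ is an ellipse with foci $p,q$ and width at most $\kappa$.

\emph{Centers.} Sample $N$ clients of $S_R$ uniformly and, if $C>0$, sample $N$ vertices in proportion to $\mu$. There are at most $2n^2$ in-balls and out-balls for $\dist$. By a union bound, we can fix samples so that every ball without a sample holds at most a $4\ln n/N$ fraction of $\mu$ and of $S_R$. Let $Z$ consist of the samples and the border.

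Take a shortest-path forest from $Z$ in $G[A]$. In the subgraph induced by $A$ and the holes, contract each component of the union of the holes. Make each border vertex that is adjacent to a hole a child of one such contracted vertex. The resulting forest has at most $3N+1$ trees. By Lemma~\ref{lem:sep}, there are $O(\sqrt N)$ shortest paths from $Z$ whose removal from $G[A]$ leaves components with at most half of $S_R$. It remains to cover the vertices of each such path by $O(\log^2n)$ suitable ellipses.

\emph{Scales.} Cover the first vertex by an ellipse of width $0$. For the other vertices, put $a(v)=\dist(Z,v)$ and $b(v)=\dist(v,Z)$. Both are at least $1$. Along an arc of the path, $a$ grows by the length of the arc and $b$ drops by at most that length, so $a+b$ is nondecreasing. We can therefore split these vertices into $O(\log n)$ subpaths, each with a scale $T$, such that the subpath has $\ell$-length at most $T$ and $32T\le a+b<64T$ on it.

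Fix such a subpath $z_0,\dots,z_m$. We have $b(z_0)+a(z_m)\ge32T$. Reversing all arcs if necessary, assume $b(z_0)\ge16T$. Then the ball $O=\{v:\dist(z_0,v)<16T\}$ avoids $Z$. It has no border vertex and at most half of $S_R$, and $\mu(O)=O(C\log n/N)$. Every set $H$ considered below lies within distance $7T$ from $z_0$, so (c) holds.

\emph{Visits.} For such a set $H$, let $\nu(H)$ be the largest number of visits by cores to $H$ such that any two on the same core are at least $T$ apart along it, in $\ell$-length. The \emph{window} of a visit consists of the arcs of its core whose tails are reached at the visit or less than $T$ after it. No core ends in $O$, so a window has length at least $T$. Its tails are within $8T$ from $z_0$. The windows of the visits counted by $\nu(H)$ are disjoint. Thus
\begin{equation}\label{eq:nu}
T\,\nu(H)\le\mu(O).
\end{equation}

Let $i\le j$, let $f(v)=\dist(z_i,v)+\dist(v,z_j)$, and let $0\le\kappa_0\le5T$. We claim that some $\kappa\in[\kappa_0,\kappa_0+T]$ satisfies
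\begin{equation}\label{eq:cross}
\chi(\{f\le\kappa\})\le26\,\nu(\{f\le\kappa_0+T\}).
\end{equation}
Choose $\kappa$ uniformly, and take a largest set of visits as in the definition of $\nu$. Around each of these visits, take the subwalk of vertices less than $T$ before or after it. By maximality, every crossing arc lies in one of these subwalks or is one of the two arcs adjoining it.

Such a subwalk has length less than $2T$. Along it, $\min\{\dist(z_i,\cdot),8T\}$ increases by at most $2T$ in total, so its total variation is at most $12T$. Likewise $\min\{\dist(\cdot,z_j),8T\}$ decreases by at most $2T$ in total and has variation at most $12T$. The sum of these two functions determines whether $f\le\kappa$. The subwalk therefore has at most $24$ crossings in expectation, which proves~\eqref{eq:cross}.

By~\eqref{eq:nu}, every ellipse obtained from~\eqref{eq:cross} satisfies (a). Taking $i=j$ and $\kappa_0=5T$ gives a cheap ellipse $H_j$ with both foci at $z_j$. Taking $\kappa_0=\dist(z_i,z_j)$ gives an ellipse $H(i,j)$ that contains $z_i,\dots,z_j$.

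\emph{Condition (b).} Let
\[K(i,j)=\{v:\dist(z_i,v)+\dist(v,z_j)\le\dist(z_i,z_j)+T\}.\]
The subpath is a shortest path, so $K(i,j)$ grows with the interval $[i,j]$. Hence $\nu(K(0,i))$ is nondecreasing in $i$, and $\nu(K(i,m))$ is nonincreasing. Split the indices into $O(\log n)$ intervals, on each of which both quantities vary by a factor of at most $2$.

Let $i\le j$ lie in one interval, and put $y=\min\{\nu(K(0,i)),\nu(K(j,m))\}$. Since $K(i,j)\subseteq K(0,j)\cap K(i,m)$, inequality~\eqref{eq:cross} gives $\chi(H(i,j))\le52y$. For a potential $\pi$, put $g=\pi(z_i)-\pi(z_j)$. We show that $yg=O(\Lambda)B(\pi)$.

If $g\le16T$, this follows from~\eqref{eq:nu} and $\mu(V)\le4C$. So assume $g>16T$. Then $\pi\ge\pi(z_i)-g/8$ on $K(0,i)$, and $\pi\le\pi(z_j)+g/8$ on $K(j,m)$. Each of these two sets has $y$ visits with disjoint windows. In each family, at most $8B(\pi)/g$ windows have $\pi$-variation above $g/8$. If $y\le16B(\pi)/g$, we are done. Otherwise, the tails of the remaining windows form sets $X,X'$ with $\mu(X),\mu(X')\ge yT/2$, and $\pi$ is larger by at least $g/2$ on $X$ than on $X'$. Lemma~\ref{lem:balance} gives $yg\le4\Lambda B(\pi)$. So $H(i,j)$ is cheap.

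\emph{Lightness.} Consider one interval $[x,x']$. If $H(x,x')$ is light, use it. Otherwise let $j$ be the first index with $H(x,j)$ heavy, and let $i$ be the last with $H(i,x')$ heavy. Use the light ellipses $H(x,j-1)$ and $H(i+1,x')$, when they are defined. Only $z_j,\dots,z_i$ can remain uncovered, and only if $j\le i$. The two heavy ellipses share a vertex, so $\dist(z_i,z_j)\le4T$. Hence $H_j$ covers $z_j,\dots,z_i$.
\end{proof}

\subsection{The hierarchy}

Let $N=\Theta((\log n/\delta)^8)$ with a large constant, and let $s=O(\sqrt N\log^2n)$ be the bound of Lemma~\ref{lem:ellipses}. We build the hierarchy from the top, placing \emph{cuts} on the tours as we go. Initially each tour is cut only at its start.

The subwalks between consecutive cuts are \emph{passages}. At each depth the passages are divided among the regions, and those of $R$ serve exactly $S_R$. If $|S_R|\ge2$, then $R$ also has a frame, and each of its passages contains one core, which includes all services of that passage. At the root, the cores are the tours, there are no holes, and the base is $r$.

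A region with at most one client passes everything to a single child. To any other region we apply Lemma~\ref{lem:ellipses}, and we split its arena into \emph{parts}, one for each child. We use the fact that sets holding at most half of $S_R$ each can be merged greedily into at most three \emph{groups} with the same property.

\emph{Case 1: some ellipse $H$ is heavy.} Both its foci are at a vertex $p$. The parts are $H$ and the groups of components of $G[A\setminus H]$. Wherever a core traverses an arc with exactly one end $z$ in $H$, insert at that end a closed walk $z\to p\to z$ of length at most $\kappa$, and cut the tour at $p$. These cuts, in any order, form a \emph{chain}.

The child of a group gets $H$ as an additional hole. Its cores are the maximal subwalks of the old cores inside the group. If $H$ has at least two clients, then by (c) it has no border vertex, so its passages all run from $p$ to $p$. They become the cores of its child, whose frame has no holes and has base $p$.

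\emph{Case 2: all the ellipses $H_1,H_2,\dots$ are light.} Let $U_i$ be a component of $G-H_i$ with at least half of $S_R$, and let $H_i^*=V\setminus U_i$. This set is connected. The parts are the sets $(A\cap H_i^*)\setminus\bigcup_{j<i}H_j^*$, and the groups of components of $G[A\setminus\bigcup_jH_j^*]$. The child of the $i$th part gets the additional holes $U_i,H_1^*,\dots,H_{i-1}^*$. The child of a group gets all the $H_j^*$. The new cores are the maximal subwalks of old cores inside a part; they run from border to border.

Suppose a core traverses an arc between two parts. Let $i$ be least such that the arc has an end in $H_i^*$. Its other end is then in $U_i$, so the first end is in $H_i$. Cut the tour at the first end, on the side facing the arc. By Lemma~\ref{lem:chain}, the cuts assigned to $H_i$ can be arranged in two sequences, which we also call \emph{chains}.

In both cases each child has at most half of $S_R$. The advice string of $R$ lists the foci and integer widths of its ellipses. With a fixed rule for ties and for grouping, it determines the frames and client sets of the children. A frame has at most $hs\le N$ holes, as Lemma~\ref{lem:ellipses} requires.

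For a chain $\Gamma$, let $x_\Gamma$ be its number of cuts, and let $p_\Gamma,q_\Gamma,\kappa_\Gamma$ be the foci and width of its ellipse. Put $p_\Gamma$ before the cuts and $q_\Gamma$ after them. In this sequence, the distance from any point to any later point is at most $2\kappa_\Gamma$.

The cores at one depth are disjoint portions of the tours. By (a) and induction on the depth, the tours always have total length at most $2L$, and
\begin{equation}\label{eq:widths}
\sum_\Gamma\kappa_\Gamma x_\Gamma\le hs\cdot O(L\log n/N)\le\delta L/20 .
\end{equation}

\subsection{Portals and the circulation}

Let $\beta=\Theta(\delta/(sh\Lambda))$ with a small constant, and let $g_\Gamma=\lfloor\beta x_\Gamma\rfloor$. The region that created $\Gamma$ gets portals at $p_\Gamma$, at $q_\Gamma$, and at every $(g_\Gamma+1)$st cut of $\Gamma$. An arc between consecutive portals of $\Gamma$ is a \emph{link}. There are at most $1/\beta+1$ links, and each skips at most $g_\Gamma$ cuts. For a cut $z$, let $z^-$ be the last portal at or before $z$ in its chain, and let $z^+$ be the first at or after it. For the initial cuts, $z^-=z^+=r$.

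Replace each leaf passage, from a cut $z$ to a cut $z'$, by the arc from $z^-$ to $z'^+$. If the passage serves a client, use two arcs through that client. These arcs lie in the bag of the leaf. At each cut $z$ that is not a portal, step backward along the link from $z^+$ to $z^-$. The resulting relaxed tours cost at most $L+5\sum_\Gamma\kappa_\Gamma x_\Gamma\le(1+\delta)L$.

Put $g_\Gamma$ copies of each link of $\Gamma$ into $Y$. This covers the backward steps, and costs at most $4\kappa_\Gamma x_\Gamma$. To complete $Y$ to a circulation, add a minimum-cost integral flow in the network with supply $g_\Gamma$ at $q_\Gamma$ and demand $g_\Gamma$ at $p_\Gamma$, for all $\Gamma$. By linear programming duality, the cost of this flow is at most
\[\Psi=\sum_\Gamma g_\Gamma\,(\pi(p_\Gamma)-\pi(q_\Gamma))^+\]
for some potential $\pi$ \emph{of the network}. It remains to show that $\Psi\le\delta L/2$.

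For a region $R$, define $\pi_R(v)=\min_{a\in P_R}(\pi(a)+d(a,v))$. This is a potential of $G$ that agrees with $\pi$ on $P_R$. Let $B_R$ be the function $B$ for the cores of $R$, and zero if $R$ has fewer than two clients. A region has at most $2s$ chains, so (b) gives
\begin{equation}\label{eq:psi}
\Psi\le O(\beta s\Lambda)\sum_RB_R(\pi_R).
\end{equation}

Reduced lengths are nonnegative. So $B_R(\pi_R)$ is at most the sum, over the passages of $R$, of twice the length plus $\pi_R(\text{start})-\pi_R(\text{end})$. For a cut $z$ of $\Gamma$ that bounds such a passage,
\[\pi(z^+)-2\kappa_\Gamma\le\pi_R(z)\le\pi(z^-)+2\kappa_\Gamma .\]
Now sum over the regions at one depth. Every cut made above this depth starts one passage and ends one. A chain $\Gamma$ therefore contributes at most
\begin{align*}
\sum_{z\in\Gamma}\bigl(\pi(z^-)-\pi(z^+)+4\kappa_\Gamma\bigr)
&\le g_\Gamma\sum_{\text{links }(a,b)}(\pi(a)-\pi(b))^++4\kappa_\Gamma x_\Gamma\\
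&\le g_\Gamma(\pi(p_\Gamma)-\pi(q_\Gamma))^++8\kappa_\Gamma x_\Gamma .
\end{align*}
The last step uses $\pi(a)-\pi(b)\ge-2\kappa_\Gamma$ and telescopes. By~\eqref{eq:widths}, the regions at one depth contribute at most $5L+\Psi$ to the sum in~\eqref{eq:psi}. Thus $\Psi\le O(\beta sh\Lambda)(5L+\Psi)$, and the choice of $\beta$ gives $\Psi\le\delta L/2$. This proves Theorem~\ref{thm:structure}.

\section{QPTAS for Capacitated Vehicle Routing}\label{sec:qptas}

We first turn relaxed tours into true tours in the same network. We then find such tours by dynamic programming.

\subsection{Restoring the loads}

\begin{lemma}\label{lem:loads}
Consider $m$ relaxed tours of total cost $L$, in a network with $n^{O(1)}$ nodes, that traverse each arc of $Y$ backward at most once in total. Suppose each serves at most $Q$ clients, and all these clients have $\rho\le D$. Then the same clients can be served by true tours in the network, at most $(1+3\ep)Q$ per tour, at cost
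\[(1+O(\ep))L+O(\ep)\,mD+O(t)\,c(Y),\qquad\text{where }t=\Theta(\ep^{-14}\log n).\]
\end{lemma}

\begin{proof}
Put $\Delta=\ep Q$, $\gamma=\ep^3Q$, and $w=\ep^5Q$. Note that a vehicle can return to the depot and come back just before serving a client, at cost at most $D$.

\emph{Step 1: quiet components.} A component of $Y$ is \emph{busy} if more than $t$ tours visit it, and \emph{quiet} otherwise. Suppose a tour steps backward in a quiet component. Delete those steps, and give the tour two copies of the component, less the arcs it had traversed backward. Viewing its other backward steps as reversed arcs, the tour is still balanced and connected. An Euler tour makes it a relaxed tour again. This costs at most $2t\,c(Y)$ in total.

Let $Y'$ be the union of the busy components. Call the depot and the nodes of $Y'$ \emph{junctions}. Split the tours at junctions into backward steps and forward \emph{segments}, and regard each segment as a single arc. Let $Z$ consist of all segments and $t+1$ copies of $Y'$, less the arcs traversed backward. Then $Z$ is a circulation on the junctions, and $c(Z)\le L+O(t)c(Y)$.

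For a nonempty set $U$ of junctions with $r\notin U$, let $\cut(U)$ count the arcs of $Z$ with exactly one end in $U$. The tours enter $U$ at most $\cut(U)$ times in total. Moreover $\cut(U)\ge t$: either $U$ splits a busy component, or it contains one and more than $t$ tours enter it.

\emph{Step 2: stages.} A tour that has served $i$ clients is in \emph{stage} $\lfloor i/w\rfloor\le\ep^{-5}$. Make one copy of each junction for each stage, but keep a single depot. Place each segment between the copies given by its initial and final stages. In each stage add two copies of $Y'$, less the arcs traversed backward in that stage. This costs $O(\ep^{-5})c(Y)$. The resulting graph is balanced, and all segments lie in the component of the depot. Split an Euler tour of that component at the depot into \emph{routes}. The stage never decreases along a route.

The \emph{charge} of a segment is the number of clients it serves, minus $w$ times its increase in stage. Any consecutive segments of one original tour have total charge in $(-w,w)$. The absolute charges on one original tour sum to at most $2Q$.

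Split each route into \emph{runs}: once a run has served $Q/\ep$ clients, start a new one at the next segment that serves a client. Insert a return to the depot before that client. There are at most $\ep m$ such returns.

\emph{Step 3: resets.} Each run starts with an independent uniform \emph{offset} in $[0,\Delta)$. Traversing a segment adds its charge to the offset. If the offset becomes at least $\Delta$, subtract $\Delta$, and record an \emph{up-reset} at the end of the segment. If it becomes negative, add $\Delta$, and record a \emph{down-reset}. The \emph{reading} is $w$ times the stage, plus the offset. Along a segment, the reading grows by exactly the number of clients served. It is nonnegative at the start of a segment and at most $(1+2\ep)Q$ at the end.

The offset is uniform at the start of every segment. So a segment causes a reset with probability $|\text{charge}|/\Delta$, and the sign of the charge determines its direction. The expected number of resets is at most $2m/\ep$. A run has at most $\ep^{-5}$ segments of negative charge, and its absolute charges sum to $O(Q/\ep)$. Hence it always has at most $b=O(\ep^{-5})$ resets.

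The \emph{class} of stage $y$ is $\lfloor wy/\gamma\rfloor\le\ep^{-3}$. Let $I_k(U)$ be the number of up-resets minus the number of down-resets that occur in $U$ at a stage of class $k$. On an original tour, consider the segments that end in $U$ at a stage of class $k$. They form intervals, and there are no more intervals than entries of the tour into $U$. Each interval has total charge in $(-w,w)$, so
\[|E[I_k(U)]|\le(w/\Delta)\cut(U)=\ep^4\cut(U).\]

The variable $I_k(U)$ is a sum of independent terms, one for each run, bounded by $b$ in absolute value. The expected number of resets in $U$ is at most $(2/\ep)\cut(U)$, so its variance is at most $(2b/\ep)\cut(U)$. By Bernstein's inequality,
\[\Pr\bigl[|I_k(U)|>2\ep^4\cut(U)\bigr]\le2\exp(-\Omega(\ep^{14}\cut(U))).\]
Since $Z$ is $t$-edge-connected, the cut-counting theorem allows a union bound over all $U$ and $k$. Together with Markov's inequality, it yields offsets for which there are at most $4m/\ep$ resets and $|I_k(U)|\le2\ep^4\cut(U)$ for all $U$ and $k$. Fix these offsets.

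\emph{Step 4: exchanging vehicles.} Give each junction $v\ne r$ the supply $I_k(\{v\})$, and let the depot absorb the total. Each cut of $Z$ has equally many arcs in both directions. By the max-flow min-cut theorem, these supplies can be routed within the capacities $4\ep^4Z$. Hence an integral flow in the network routes them at cost at most $4\ep^4c(Z)$. The same holds for the negated supplies. Over all classes, these flows cost $O(\ep)c(Z)$.

Break the routes at all resets away from the depot, and decompose the flows into paths. Along the first flow of class $k$, a vehicle arriving at an up-reset moves to a down-reset of that class and takes over its route. Along the second flow, a vehicle arriving at a down-reset takes over at an up-reset. A path may be trivial, and it may start or end at the depot instead. Call a move between two resets a \emph{transfer}. A transfer changes the vehicle's reading by at most $\gamma+2w\le2\gamma$. There are at most $8m/\ep$ transfers.

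We now have closed walks, which we split at every visit to the depot. By following the reading, we see that a tour with $\tau$ transfers serves at most $(1+2\ep)Q+2\gamma\tau$ clients. A closed walk that avoids the depot serves at most $2\gamma\tau$. The union of the routes is connected, so the walks that avoid the depot can be spliced into tours one at a time. This preserves the first bound.

Finally, suppose a tour serves more than $(1+3\ep)Q$ clients. Then $2\gamma\tau>\ep Q$. Split it into tours of at most $Q$ clients, using at most $2+2\gamma\tau/Q\le6\ep^2\tau$ returns to the depot. In total this adds $O(\ep m)$ returns.
\end{proof}

\subsection{Dynamic program}

Apply Theorem~\ref{thm:structure} to an optimal solution, with $\delta=\ep/(t\log n)$. Divide the tours into $O(\log n)$ sets according to the least power of two $D$ that bounds $\rho$ on their clients. Each tour has length at least $D/2$, so the terms $mD$ sum to at most $2\,OPT$. Apply Lemma~\ref{lem:loads} to each set. The network then contains tours of cost $(1+O(\ep))OPT$ that serve at most $(1+3\ep)Q$ clients each. The following lemma completes the proof of Theorem~\ref{thm:main}.

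\begin{lemma}
In time $2^{(\log n/\ep)^{O(1)}}$, one can find tours of no greater cost that serve at most $e^\ep(1+3\ep)Q$ clients each.
\end{lemma}

\begin{proof}
A \emph{trip} of a region $R$ is a walk whose ends lie in the bag of the parent of $R$, and whose inner nodes are owned by $R$ or its descendants. The trips of the root are the tours. Every arc lies within a bag, so a trip of $R$ consists of trips of its children and arcs within $P_R$. By the triangle inequality, we may replace a trip that serves no client by one arc. Each region then has at most $n$ trips.

A trip of a leaf has \emph{rounded load} $1$. For any other trip, add the rounded loads of the children's trips in it, and round up to a power of $1+\ep/h$. The rounded load is between the true load and $e^\ep$ times the true load. The \emph{type} of a trip consists of its two ends and its rounded load. There are $(\log n/\ep)^{O(1)}$ types. A \emph{signature} lists the number of trips of each type.

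The algorithm is recursive. A call is given the advice strings and portals of the ancestors of $R$, and hence $S_R$. For each signature, it returns the cheapest set of trips it finds that serve $S_R$. Leaves are solved directly. Any other call tries every advice string and set of portals, discarding advice that does not yield a partition as in the construction. It calls itself on the children and tries every combination of their signatures.

For each combination, it concatenates the children's trips optimally, appending one at a time with connecting arcs. A state of this inner program records the unused child trips by type, the finished trips by type, and the ends and contents by type of the trip under construction. At the root, we take the cheapest signature whose rounded loads are at most $e^\ep(1+3\ep)Q$.

The recursion has depth $h$. Its branching and its numbers of states are $2^{(\log n/\ep)^{O(1)}}$. Every result is a valid set of tours in $G$, and the hierarchy of Theorem~\ref{thm:structure} is among those tried.
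\end{proof}

\section{Efficient PTAS for Bounded Capacity}\label{sec:eptas}

In this section we prove Theorem~\ref{thm:eptas}. Lengths are arbitrary.

\emph{Bands.} As in~\cite{BKS}, we first divide the clients into bands. Clients with $\rho=0$ are served for free. Let $\lambda=Q/\ep$. For a shift $x\in\{0,\dots,1/\ep-1\}$, cut the range of $\rho$ at the powers $\lambda^j$ with $j\equiv x\pmod{1/\ep}$.

Take an optimal tour whose largest value of $\rho$ is $D$. Serving its clients with $\rho\le D/\lambda$ individually costs at most $\ep D$. Its other clients lie in one band for all but one shift, and for that shift we can duplicate the tour. So for some shift, the optima of the bands sum to at most $(1+2\ep)OPT$.

We try all shifts and solve each band separately. After scaling, a band has $\lambda^{-1/\ep}\le\rho\le1$. By~\eqref{eq:lb}, it suffices to achieve additive error $O(\eta|S|)$, where $\eta=\ep\lambda^{-1/\ep}/Q$. Put $K=\lceil1/\eta\rceil$ and $M=Q^2K^3$.

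\emph{Decomposition.} Call the shortest path between two consecutive clients of a tour a \emph{flight}. Replacing a flight by a return to the depot costs at most $2$. We may therefore assume that flights have length at most $2$, and restrict $G$ to the vertices with $\rho\le4$. Fix a shortest-path tree out of $r$.

Build a tree of client sets, with $S$ at the root. For a set $S'$ with at least two clients, Lemma~\ref{lem:sep} gives three root paths whose removal leaves components with at most half of $S'$. Merge these components, and the individual clients on the paths, into at most three children of size at most $|S'|/2$. A flight between different children meets one of the three paths. We assign it to $S'$.

For some $B=M^j$ with $0\le j<K$, at most $|S|/K$ optimal flights are assigned to sets of size in $(B,BM]$. We try each $j$, and in the analysis we replace those flights by returns to the depot. Call the maximal sets of size at most $B$ \emph{clusters}, and the sets of size above $BM$ \emph{large}. Every remaining flight has both ends in one cluster, or meets a path of a large set that contains both its ends.

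\emph{Linear program.} A \emph{channel} consists of a large set, one of its three paths, and a level in $\{1,\dots,Q-1\}$. A \emph{configuration} of a cluster partitions its clients into sequences, and gives consecutive ranks from $\{1,\dots,Q\}$ along each sequence. A sequence with ranks $i,\dots,i'$ needs a \emph{source} and a \emph{sink}. The source is the depot or a vertex on a channel of level $i-1$. The sink is the depot or a vertex on a channel of level $i'$. Only channels of large sets that contain the cluster may be used.

The linear program has a probability for each configuration of each cluster. For each client and rank, it has variables that divide among the possible sources the probability that a sequence starts there, and similarly for sinks. For each channel and each of its vertices, the expected numbers of arrivals and departures must be equal. The objective is the expected length of the sequences, including the shortest paths from their sources and to their sinks. The program has size $(BQ)^{O(B)}n^{O(1)}$, and its value is at most $OPT+O(\eta|S|)$.

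\emph{Rounding.} Each cluster independently samples a configuration, and then its sources and sinks. For a channel, let $\Delta$ be the largest absolute difference between arrivals and departures on a prefix of its path. Send $\Delta$ empty vehicles from the depot along the path. The number of vehicles on the path then stays between $0$ and $2\Delta$. Those left at the end return to the depot, and the extra cost is at most $8\Delta$. Ranks increase along every walk of the resulting flow, so it decomposes into tours of at most $Q$ clients.

Consider a channel of $S'$, and let $F\le|S'|$ be its expected number of arrivals. Choose $O(K)$ prefixes, including the empty and the full one, so that consecutive ones differ by one vertex or by at most $F/K$ expected arrivals. A cluster contributes at most $B$ arrivals, so the count on each prefix has variance at most $BF$. The largest deviation over all prefixes is at most $F/K$ plus the square root of the sum of squared deviations on the chosen ones. Departures behave in the same way. Hence
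\[E[\Delta]=O\bigl(F/K+\sqrt{KB|S'|}\bigr).\]

The values $F$ sum to at most $|S|$, and a large set has at most $3Q$ channels. Sets with sizes in $(2^iBM,2^{i+1}BM]$ are disjoint, so $\sum_{S'\text{ large}}\sqrt{|S'|}=O(|S|/\sqrt{BM})$. The expected extra cost is therefore $O(|S|/K+Q|S|\sqrt{K/M})=O(\eta|S|)$.

To derandomize, fix the choices one at a time, replacing each sum of squares in this bound by its conditional expectation. Since the square root is concave, some choice never increases the bound. This proves Theorem~\ref{thm:eptas}.

\section{Hardness for Unbounded Capacity}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. One-way streets force an inequality between two indices, and the capacity forces the opposite inequality. Woeginger~\cite{Woeginger} used opposing inequalities in a similar way for vector packing. The coloring gadget is related to the timetable problem of Even, Itai, and Shamir~\cite{EIS}.

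An instance of three-dimensional matching has disjoint sets $E_0,E_1,E_2$ of $N$ elements each, and a set $\mathcal T\subseteq E_0\times E_1\times E_2$ of triples. Petrank~\cite{Petrank} showed that, for some $\xi>0$, it is NP-hard to distinguish instances with $N$ disjoint triples from instances with at most $(1-\xi)N$. This holds even if each element lies in at least one and at most a constant number of triples.

\emph{Construction.} Number the triples $1,\dots,|\mathcal T|$ and the elements $1,\dots,3N$. Take a grid with columns $0,\dots,3N$ and rows $1,\dots,|\mathcal T|+1$, whose arcs point right and up and have length $0$. Add an arc of length $0$ from the depot to the lower left corner, and an arc of length $1$ from the upper right corner to the depot.

An \emph{item} is a vertex attached to a grid point by an entering arc of length $1$ and a leaving arc of length $0$. Its \emph{size} is its number of clients. These are leaves joined to it in both directions by arcs of length $0$. The graph is planar.

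Let $\lambda=10(|\mathcal T|+3N)$ and $Q=342\lambda$. Colors are $0,1,2$, with addition modulo $3$. We create the following items.
\begin{itemize}[nosep]
\item For each triple $t$ and color $j$, a \emph{start} item at $(0,t)$ of size $(100+j)\lambda-t$.
\item For each triple $t$ and element $e\in t$, a \emph{middle} item at $(e,t)$ of size $110\lambda+t-e$.
\item For each element $e\in E_i$, as many \emph{end} items at $(e,|\mathcal T|+1)$ as there are triples containing $e$. One has color $i$, and the others have color $i+1$. An end item of color $j$ has size $(132-j)\lambda+e$.
\end{itemize}
There are $m=3|\mathcal T|=O(N)$ items of each kind. Each color has $|\mathcal T|$ start items and $|\mathcal T|$ end items, so the total size is exactly $mQ$.

\emph{Completeness.} Given a perfect matching, consider a triple $t$ and its element $e\in E_i$. Give the middle item at $(e,t)$ color $i$ if $t$ is in the matching, and color $i+1$ otherwise. Serve it on one tour together with a start item of $t$ and an end item of $e$, both of that color. This uses each item once, fills each tour exactly, and costs $4m$.

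\emph{Soundness.} Suppose a solution costs at most $(4+\zeta)m$. Split its tours at the depot. The cost is the number of tours plus the number of entries into items. There are at least $m$ tours and at least $3m$ entries, so each count exceeds its lower bound by at most $\zeta m$.

At most $2\zeta m$ tours enter an item that is entered more than once. The unused capacity is at most $\zeta mQ$, so at most $684\zeta m$ tours serve at most $Q-\lambda/2$ clients. Call the other tours \emph{good}. There are at least $m-O(\zeta m)$ of them.

A good tour serves whole items, and their sizes sum to a number in $(Q-\lambda/2,Q]$. Four items are too large. So there are at most three, and their coefficients of $\lambda$ sum to exactly $342$. This is possible only with one item of each kind, where the start and end items have the same color. Give that color to the middle item.

Let the three items be at $(0,t)$, $(e,t')$, and $(e',|\mathcal T|+1)$. The grid forces $t\le t'$ and $e\le e'$. The tour serves $Q+(t'-t)+(e'-e)$ clients, so the capacity forces $t=t'$ and $e=e'$.

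Call a triple \emph{clean} if its three middle items lie in good tours. All but $O(\zeta m)$ triples are clean. The middle items of a clean triple have distinct colors, and the one for $E_i$ has color $i$ or $i+1$. So either all three have color $i$, in which case we \emph{select} the triple, or all three have color $i+1$.

Each $e\in E_i$ has only one end item of color $i$, so the selected triples are disjoint. If all triples containing $e$ are clean, they use all its end items, so one of them is selected. Hence $N-O(\zeta N)$ triples are selected. For a small enough constant $\zeta$, this exceeds $(1-\xi)N$, which proves Theorem~\ref{thm:hard}.

\section{Conclusion}\label{sec:conclusion}

Vehicle routing in planar digraphs has an efficient PTAS when the capacity is bounded. When the capacity is unbounded, it is APX-hard, but it has a QPTAS once the capacity may be exceeded by a factor $1+\ep$. We do not know whether the running time in Theorem~\ref{thm:main} can be made polynomial. We also do not know the best approximation ratio with exact capacities, or whether Theorem~\ref{thm:structure} extends to digraphs that exclude a fixed minor.

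\end{document}
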